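# Geometric local systems on very general curves have exponentially large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Landesman and Litt proved that an integral variation of Hodge structure with infinite monodromy on a very general $n$-pointed curve of genus $g$ has rank at least $2\sqrt{g+1}$. Under the same hypotheses we prove that the rank is at least $2^{(g-87)/48}$. Examples of exponential rank exist, so this is optimal up to the constants in the exponent.

## 1. Introduction

We work over $\mathbb C$ and abbreviate "polarizable complex variation of Hodge structure" to PVHS. A point of $\mathcal M_{g,n}$ is *analytically very general* if it avoids a set that is locally a countable union of nowhere dense closed analytic subsets.

**Theorem A.** *Let $(C,x_1,\dots,x_n)$ be an analytically very general hyperbolic $n$-pointed curve of genus $g$, and put $C^\circ=C\setminus\{x_1,\dots,x_n\}$. Let $K$ be a number field and $\mathbb V$ an $\mathcal O_K$-local system of rank $r$ on $C^\circ$ with infinite monodromy. Suppose that $\mathbb V\otimes_\iota\mathbb C$ underlies a PVHS for every embedding $\iota:K\to\mathbb C$. Then*
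$$r\ \ge\ 2^{(g-87)/48}.$$

### Previous results

Under exactly these hypotheses, Landesman and Litt proved $r\ge2\sqrt{g+1}$ [LL1, Theorem 1.2.5]. They asked whether this is sharp, and whether a bound linear in $g$ could fail [LL1, Question 8.1.1]. In [LL2] they proved that surface group representations with finite mapping class group orbit and rank less than $\sqrt{g+1}$ have finite image. Morris [Mo] extended the method of [LL1] to take account of the length of the Hodge filtration and of Hodge loci of positive codimension.

To my knowledge, no general lower bound growing faster than $\sqrt g$ was known. Theorem A is stronger than the bound $2\sqrt{g+1}$ for all $g\ge340$. The constants have not been optimized, and for small $g$ the older bound remains better.

**Corollary.** *Let $C^\circ$ be as in Theorem A, with $g\ge 2$.*

1. *The least rank $r_{\min}$ of a local system of geometric origin on $C^\circ$ with infinite monodromy satisfies*
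$$2^{(g-87)/48}\le r_{\min}\le 12g\cdot36^g.$$
*Thus $\log r_{\min}$ has order exactly $g$, uniformly in $n$.*
2. *A non-isotrivial abelian scheme over $C^\circ$ has relative dimension at least $2^{(g-135)/48}$. The same bound holds for the genus of a non-isotrivial smooth proper family of curves over $C^\circ$.*
3. *If $1<r<2^{(g-87)/48}$, local systems of geometric origin are not Zariski dense in the rank $r$ character variety of $C^\circ$.*

*Proof.* The lower bounds and (3) follow from Theorem A by the deductions in [LL1, §§7.3–7.5]. For the upper bound, take the Kodaira–Parshin family with group $S_3$ from [LL1, §5]. Each fibre is a disjoint union of at most $6^{2g}$ curves of genus $6g-3$. The flat bundle given by its first cohomology is shown there not to be semistable, so its monodromy is infinite. ∎

### Method

The proof does not use the Clifford-type estimates of [LL1]. Its main step is topological.

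Let $\Sigma=\Sigma_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures. Mapping class groups, written $\operatorname{Mod}$, fix punctures and boundary pointwise. A representation of $\pi_1\Sigma$ is *MCG-finite* if its isomorphism class has finite orbit under $\operatorname{Mod}(\Sigma)$.

**Theorem B.** *Let $\rho:\pi_1\Sigma\to \mathrm{GL}_r(\mathcal O_K)$ be MCG-finite as a representation over $K$, with $r<2^{(g-87)/48}$. Then some simple closed curve cuts $\Sigma$ into two subsurfaces $S,R$ of positive genus such that $\rho(\pi_1S)$ and $\rho(\pi_1R)$ are both virtually unipotent.*

The exponential comes from §2. There an averaging procedure halves the mean squared displacement of simple loops at the cost of six handles. In §3 we deduce that, after removing $O(\log r)$ handles and semisimplifying, $\rho$ has finite orbit as a homomorphism, and not merely up to conjugacy. In §4 we show that such homomorphisms have finite image on subsurfaces. Theorem B follows in §5, and Theorem A follows from it by degeneration in §6.

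Several ideas are borrowed. Products of loops on distinct handles are used as simple loops in [DT]. Random subproducts come from [BLS]. Lemma 4.1 is modelled on Keel's first-order obstruction to semiampleness [Ke, §3].

### Results used

Besides standard facts on mapping class groups [FM] and CAT(0) spaces [BH, St], we use the following. Call a PVHS *integral* if its monodromy is conjugate into $\mathrm{GL}_m(\mathbb Z)$.

**(EK)** [EK, Theorems 5.11 and 1.1]. Let $M$ be a connected quasi-projective variety, finite étale over $\mathcal M_{g,n}$, with its universal punctured curve.

- (a) Consider the covering space of $M$ that parametrizes isomorphism classes of rank $m$ local systems on the fibres. The classes underlying an integral PVHS form a closed analytic subset which is finite over $M$.
- (b) Suppose the local system of an integral PVHS on one fibre has finite $\pi_1M$-orbit. Then, after a finite étale base change, the variation extends to an integral PVHS on the total space.

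**(Sh)** The reductive Shafarevich morphism ([Ey]; see [DY] and [BBT] for an individual representation). Let $Z$ be a smooth projective variety and $\tau$ a semisimple complex representation of $\pi_1Z$. There is a morphism from $Z$ to a projective variety that contracts an irreducible subvariety $E$ to a point if and only if $\tau$ has finite image on the fundamental group of the normalization of $E$.

**(H)** [Sc, Gr, Si]. An integral PVHS on the complement of a normal crossings divisor has quasi-unipotent local monodromy. If the local monodromy is unipotent, the Hodge filtration extends to subbundles $F^p$ of Deligne's canonical extension. On a complete curve one then has $\deg F^p\ge0$, with equality only if $F^p$ is flat.

## 2. Averaging over simple loops

Fix a base point $*\in\Sigma$. Choose simple loops
$$\gamma_1,\dots,\gamma_n,\ \alpha_g,\beta_g,\ \dots,\ \alpha_1,\beta_1$$
that generate $\pi=\pi_1(\Sigma,*)$ and meet only at $*$. Here $\gamma_j$ surrounds the $j$-th puncture and $\alpha_i,\beta_i$ span the $i$-th handle. We arrange their ends around $*$ as follows. First come $\gamma_1,\dots,\gamma_n$, each in the order (out, in). Then come the handles $g,\dots,1$, each in the order ($\alpha_i$ out, $\beta_i$ out, $\alpha_i$ in, $\beta_i$ in).

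Let $S_k$ be the subsurface with one boundary component carrying the handles $1,\dots,k$, with $*\in\partial S_k$. Let $R_k$ be the closure of its complement. Put $S_0=\{*\}$ and $R_0=\Sigma$. Let $\mathcal X_k\subset\pi$ be the set of nonseparating simple loops in $R_k$ based at $*$. We need two facts.

**(F1)** Mapping classes supported in $R_k$ and fixing $*$ act trivially on $\pi_1S_k$. By the change of coordinates principle, they act transitively on $\mathcal X_k$ up to inversion.

**(F2)** Every ordered subproduct of $\gamma_1\cdots\gamma_n\,\alpha_g\beta_g\cdots\alpha_{k+1}\beta_{k+1}$ containing some $\alpha_i$ or $\beta_i$ lies in $\mathcal X_k$.

To see (F2), erase the unused loops. The incoming end of each factor is then adjacent to the outgoing end of the next. Pushing these corners off $*$ gives a simple loop. It is nonseparating because its homology class in the closed surface is nonzero.

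Let $\rho:\pi\to\mathrm{GL}(W)$ be an MCG-finite complex representation. Let $\Omega$ be the set of homomorphisms conjugate to $\rho\circ f$ for some $f\in\operatorname{Mod}(\Sigma,*)$. We write $\mathbf E$ and $\mathbf P$ for expectation and probability with respect to the uniform measure on the finite set $\Omega/\mathrm{GL}(W)$. This measure is invariant under $\operatorname{Mod}(\Sigma,*)$.

**Proposition 2.1.** *Let $N=\dim W$, let $l$ be an integer with $2^l>64N^2$, and put $b=6l$. Suppose $g\ge b+1$. With probability greater than $1/2$, an element $\varphi\in\Omega$ has the following property:*

$(\star)$ *If $v\in W$ and $\lambda\in W^*$ are fixed by $\varphi(\pi_1S_b)$, then $\lambda(\varphi(w)v)=\lambda(v)$ for every $w\in\pi_1R_b$.*

### The space of filtrations

Let $\mathfrak F$ be the set of decreasing real filtrations of $W\oplus W$. Such a filtration $\Phi$ is given by a basis $(e_i)$ and real weights $(s_i)$, via $\Phi^t=\operatorname{span}\{e_i:s_i\ge t\}$. Any two filtrations $\Phi,\Phi'$ have a common adapted basis, and one sets
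$$d(\Phi,\Phi')^2=\sum_i(s_i-s_i')^2.$$
Geodesics interpolate the weights linearly.

The space $\mathfrak F$ is the product of $\mathbb R$ with the Euclidean cone over a spherical building. It is therefore a complete CAT(0) space [BH, II.10A.4 and II.3.14].

Consequently a finite family of points $p_1,\dots,p_m$ has a unique barycentre $q$, the minimizer of the mean squared distance to the $p_i$. It lies in their closed convex hull. If $\nu$ is the minimum value, then [St, §§4, 6]
$$\frac1m\sum_i d(z,p_i)^2\ \ge\ \nu+d(z,q)^2\qquad\text{for all }z\in\mathfrak F.\tag{1}$$

Given $\varphi\in\Omega$, let $\pi$ act on $W\oplus W$ by $\varphi\oplus1$, and hence on $\mathfrak F$ by isometries. We denote this action by $x\cdot\Phi$.

Call a map $p:\Omega\to\mathfrak F$ *$k$-local* if

- $p(\varphi)$ depends only on $\varphi|_{\pi_1S_k}$, and
- $p(a\varphi a^{-1})=(a\oplus a)\,p(\varphi)$ for all $a\in\mathrm{GL}(W)$.

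For such $p$ put
$$D(p)=\mathbf E\,d(p,x\cdot p)^2,\qquad x\in\mathcal X_k.$$
By (F1), this does not depend on $x$. A $k$-local map is also $k'$-local for $k\le k'<g$, with the same value of $D$.

**Lemma 2.2.** *Let $p$ be $k$-local, with $k+7\le g$. There is a $(k+6)$-local map $q$ with $D(q)\le D(p)/2$ such that each $q(\varphi)$ lies in the closed convex hull of $\pi_1S_{k+6}\cdot p(\varphi)$.*

*Proof.* For $0\le j\le7$ let
$$P_j=\{\alpha_{k+j}^{\epsilon_j}\cdots\alpha_{k+1}^{\epsilon_1}:\epsilon_i\in\{0,1\}\}.$$
Let $q_j$ be the barycentre of $(y\cdot p)_{y\in P_j}$, and let $\nu_j$ be the corresponding minimum value. Then $q_j$ is $(k+j)$-local, $q_0=p$, and $\nu_0=0$.

With $x=\alpha_{k+j+1}$ we have $P_{j+1}=P_j\sqcup xP_j$. Apply (1) to each half, at the point $z=q_{j+1}$:
$$\nu_{j+1}\ \ge\ \nu_j+\tfrac12d(q_{j+1},q_j)^2+\tfrac12d(q_{j+1},x\cdot q_j)^2\ \ge\ \nu_j+\tfrac14d(q_j,x\cdot q_j)^2.$$
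By (F2), every nontrivial element of $P_7$ lies in $\mathcal X_k$. Evaluating the mean squared distance at $p$ therefore gives $\mathbf E\,\nu_7\le D(p)$. Hence
$$\sum_{j=0}^6D(q_j)\le4D(p).$$
The term $j=0$ equals $D(p)$, so one of the other six terms is at most $D(p)/2$. ∎

### Proof of Proposition 2.1

Let $p_0$ be the filtration with weights $0$ and $1$ whose step of weight $1$ is the diagonal of $W\oplus W$. It is $0$-local, and $D(p_0)\le2N$. Applying Lemma 2.2 $l$ times gives a $b$-local map $\Phi$ with
$$D(\Phi)\le 2N\cdot2^{-l}.$$

*Step 1: trapping the filtration.* For $\varphi\in\Omega$ define
$$Y=\{(v,v):v\in W^{\pi_1S_b}\},\qquad Y'=\{(u,u'):\lambda(u)=\lambda(u')\text{ for all }\lambda\in(W^*)^{\pi_1S_b}\}.$$
Let $\mathcal K$ be the set of filtrations $\Psi$ with weights in $[0,1]$ such that $Y\subset\Psi^1$ and $\Psi^{>0}\subset Y'$.

This set is convex. Indeed, an interior point of the geodesic from $\Psi_1$ to $\Psi_2$ has steps $\Psi_1^1\cap\Psi_2^1$ and $\Psi_1^{>0}+\Psi_2^{>0}$ in these two positions. It is also closed. If $\Psi_i\to\Psi$ with $\Psi_i\in\mathcal K$, common bases show that $\Psi$ has weights in $[0,1]$, and that $\Psi_i^1\subset\Psi^1$ and $\Psi^{>0}\subset\Psi_i^{>0}$ for large $i$.

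Finally, $\mathcal K$ is $\pi_1S_b$-invariant and contains $p_0$. Lemma 2.2 therefore gives $\Phi(\varphi)\in\mathcal K$, so
$$Y\subset\Phi^t\subset Y'\qquad(0<t<1).\tag{2}$$

*Step 2: choosing one step of the filtration.* Fix $x\in\mathcal X_b$. Let $s_i$ and $s_i'$ be the weights of $\Phi$ and $x\cdot\Phi$ in a common basis. Since $\sum s_i=\sum s_i'$,
$$\int_0^1\dim\frac{\Phi^t}{\Phi^t\cap x\cdot\Phi^t}\,dt=\frac12\sum_i|s_i-s_i'|\le\frac12\sqrt{2N}\;d(\Phi,x\cdot\Phi).$$
Taking expectations and using Cauchy–Schwarz,
$$\int_0^1\mathbf P(x\cdot\Phi^t\ne\Phi^t)\,dt\le N2^{-l/2}<\tfrac18.$$
Choose $t\in(0,1)$ at which the integrand is less than $1/8$, and put $L=\Phi^t$. By (F1),
$$\mathbf P(x\cdot L\ne L)<\tfrac18\qquad\text{for every }x\in\mathcal X_b.\tag{3}$$

*Step 3: invariance under all of $\pi_1R_b$.* Let $z$ be a uniformly random ordered subproduct of $\gamma_1\cdots\gamma_n\alpha_g\beta_g\cdots\alpha_{b+1}\beta_{b+1}$, independent of $\varphi$.

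Fix $\varphi$ for which $L$ is not $\pi_1R_b$-invariant. Let $y$ be the first generator in the list that moves $L$. Write $z=uy^\epsilon u'$, where $u$ stabilizes $L$. At most one of $u'$ and $yu'$ stabilizes $L$, so $z$ moves $L$ with probability at least $1/2$. By (F2), $z\notin\mathcal X_b$ with probability at most $1/4$. So with probability at least $1/4$, the element $z$ lies in $\mathcal X_b$ and moves $L$.

Comparing with (3), we see that $L$ is $\pi_1R_b$-invariant with probability greater than $1/2$. In that case, let $v\in W^{\pi_1S_b}$ and $w\in\pi_1R_b$. By (2), $(v,v)\in L$, so $(\varphi(w)v,v)\in L\subset Y'$. This is $(\star)$. ∎

## 3. Removing the conjugation

Write $S=S_b$ and $R=R_b$. Since $*\in\partial R$, the group $\operatorname{Mod}(R)$ acts on $\pi_1(R,*)$ by automorphisms.

**Proposition 3.1.** *Let $\rho:\pi\to\mathrm{GL}(V)$ be an MCG-finite complex representation such that $\operatorname{End}V$ satisfies $(\star)$. Let $\sigma$ be the representation of $\pi_1R$ on the associated graded $\operatorname{gr}V$ of the socle filtration of $V|_{\pi_1R}$. Then $\sigma\circ f=\sigma$ for all $f$ in a finite-index subgroup of $\operatorname{Mod}(R)$.*

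*Proof.* Consider the group of pairs $(f,m)\in\operatorname{Mod}(R)\times\mathrm{GL}(V)$ with $\rho\circ f=m\rho m^{-1}$ on $\pi$. It surjects onto a finite-index subgroup of $\operatorname{Mod}(R)$. Each such $m$ commutes with $\rho(\pi_1S)$ and normalizes $\rho(\pi_1R)$. In particular, $m$ preserves the socle filtration.

Let $M\subset\mathrm{GL}(\operatorname{gr}V)$ be the Zariski closure of the group of induced maps. Let $G$ be the Zariski closure of the image of $\sigma$. Then $G$ is reductive and is normalized by $M$. It suffices to show that the identity component $M^\circ$ centralizes $G$.

For two matrices $m,m'$ as above, apply $(\star)$ to $v=m$ and $\lambda=\operatorname{tr}(\,\cdot\,m')$. Passing to the associated graded and then to Zariski closures gives
$$\operatorname{tr}(ama^{-1}m')=\operatorname{tr}(mm')\qquad(a\in G,\ m,m'\in M).\tag{4}$$
By bilinearity, (4) holds on the linear span of $M$, which contains $\operatorname{Lie}M$.

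Let $\mathfrak s$ be a simple ideal of $\operatorname{Lie}G$, and let $\xi\in\operatorname{Lie}M$. Then $\xi$ acts on $\mathfrak s$ by a derivation. So there is $\eta\in\mathfrak s$ such that $\xi-\eta$ centralizes $\mathfrak s$. It follows that $\xi-\eta$ is trace-orthogonal to $[\mathfrak s,\mathfrak s]=\mathfrak s$. For $a$ in the connected subgroup with Lie algebra $\mathfrak s$, (4) gives
$$0=\operatorname{tr}\big((a\xi a^{-1}-\xi)\xi\big)=\operatorname{tr}\big((a\eta a^{-1}-\eta)\eta\big).$$
If $\eta\ne0$, the elements $a\eta a^{-1}-\eta$ span a nonzero ideal, hence all of $\mathfrak s$. This contradicts the nondegeneracy of the trace form on $\mathfrak s$. So $\eta=0$.

By rigidity of tori, $M^\circ$ also centralizes the connected centre of $G^\circ$. Thus $M^\circ$ centralizes $G^\circ$.

Finally, let $a\in G$ and $m\in M^\circ$, and put $c=ama^{-1}m^{-1}$. Since $M^\circ$ is connected, $c\in G^\circ$. Both $m$ and $ama^{-1}$ centralize $G^\circ$, so $c$ is central in $G^\circ$ and hence semisimple. As $c$ commutes with $m$, we have $c^j=am^ja^{-1}m^{-j}$. By (4), $\operatorname{tr}c^j=\dim V$ for all $j$. So $c$ is also unipotent, and $c=1$. ∎

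## 4. Homomorphisms with finite orbit

This section makes no assumption on the rank.

**Lemma 4.1.** *Let $X$ be a smooth projective curve of genus $h\ge2$ with $\operatorname{End}\operatorname{Jac}X=\mathbb Z$. Write $(x,p,q)$ for points of $X^3$, and $\Delta_{xp},\Delta_{xq},\Delta_{pq}$ for the diagonals. Let $H$ be an effective divisor on $X^3$ with*
$$H\cap(\Delta_{xp}\cup\Delta_{xq})\subset\Delta_{pq}.$$
*Then $H$ has degree zero on the curves $X\times\{(p,q)\}$.*

*Proof.* Let $\omega$ be the canonical bundle of $X$. We have $\operatorname{Pic}(X^2)=\operatorname{Pic}X\oplus\operatorname{Pic}X\oplus\mathbb Z\Delta$. By the theorem of the cube,
$$\mathcal O(H)=(A\boxtimes A_1\boxtimes A_2)(c_1\Delta_{xp}+c_2\Delta_{xq}+e\Delta_{pq}).$$
Its restriction to $\Delta_{xp}\cong X^2$ is
$$\big((A\otimes A_1\otimes\omega^{-c_1})\boxtimes A_2\big)\big((c_2+e)\Delta\big).$$
By hypothesis this is a power of $\mathcal O(\Delta)$. Hence $A_2$ is trivial and $A\otimes A_1=\omega^{c_1}$. Symmetrically, $A_1$ is trivial and $A=\omega^{c_2}$. Thus $c_1=c_2=:c$, and the degree in question is $2hc$.

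Suppose $c\ne0$. Let $s$ be a rational section of $\mathrm{pr}_x^*\omega^c$ with divisor $H-c\Delta_{xp}-c\Delta_{xq}-e\Delta_{pq}$. For $x$ and $p$ in a disc with coordinate $z$, and for $q\in X$, write
$$s=f_z(x,p,q)\left(\frac{dz(x)}{z(x)-z(p)}\right)^{c}.$$
The meromorphic function $f_z$ is holomorphic and nonzero near each point $(p,p,q)$ with $p\ne q$. Therefore
$$u_z(p,q)=\frac{\partial\log f_z}{\partial z(x)}\bigg|_{x=p}$$
is meromorphic, with poles only along $p=q$. Under a change of coordinate $z=\psi(w)$, Taylor expansion gives
$$u_w=\psi'\,u_z+\frac c2\,\frac{\psi''}{\psi'},\tag{5}$$
where the derivatives of $\psi$ are evaluated at $w(p)$.

Suppose the $u_z$ have a pole of order $k\ge1$ along the diagonal. By (5), their leading coefficients glue to a nonzero holomorphic section of $\omega\otimes\mathcal O(k\Delta)|_\Delta=\omega^{1-k}$. This forces $k=1$.

So for fixed $p$, the function $q\mapsto u_z(p,q)$ on $X$ has at most one simple pole. It is therefore constant. Now (5) says that the functions $2u_z/c$, which depend on $p$ alone, define a holomorphic affine connection on $X$. This is impossible, because $\deg\omega\neq0$. ∎

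A *framed* local system on a compact surface with boundary is a local system together with a basis of its stalk at one chosen point of each boundary circle. The mapping class group acts on isomorphism classes of framed local systems.

**Proposition 4.2.** *Let $Q$ be a compact surface of genus $h\ge2$ with two boundary circles. Let $\mathbb L$ be a framed complex local system on $Q$ with finite $\operatorname{Mod}(Q)$-orbit. Suppose its monodromy has finite order around every curve that bounds a pair of pants together with $\partial Q$. Then $\mathbb L$ has finite monodromy.*

*Proof.* Suppose the monodromy is infinite. We construct a divisor contradicting Lemma 4.1.

*Step 1: extending the monodromy.* Choose an interior point $x$ and put $G=\operatorname{Mod}(Q,x)$. Consider the Birman sequence
$$1\to\pi_1(Q,x)\to G\to\operatorname{Mod}(Q)\to1.$$
Let $G_1\subset G$ be the preimage of the stabilizer of $\mathbb L$. For $f\in G_1$ there is a unique isomorphism $f_*\mathbb L\cong\mathbb L$ respecting the framings. Its action on the stalk at $x$ defines a representation
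$$\theta:G_1\to\mathrm{GL}(\mathbb L_x),$$
whose restriction to the point-pushing subgroup $\pi_1(Q,x)$ is the monodromy representation.

Let $A$ be any collar of a boundary circle that contains $x$ in its interior. The mapping classes supported outside $A$ form a subgroup $G_A$ which surjects onto $\operatorname{Mod}(Q)$. For $f\in G_A\cap G_1$, the above isomorphism is the identity at the framing point, hence on all of $A$. So $\theta$ is trivial on $G_A\cap G_1$. In particular, $\theta(G_1)$ equals the monodromy group of $\mathbb L$.

This group has a torsion-free finite-index subgroup $\Lambda$ admitting a semisimple representation $\tau$ with infinite image. Indeed, choose $\Lambda$ by Selberg's lemma. If its semisimplification has infinite image, take that for $\tau$. Otherwise shrink $\Lambda$ to a nontrivial finitely generated unipotent group. Such a group surjects onto $\mathbb Z$, which embeds in $\mathbb C^*$. Put $G'=\theta^{-1}(\Lambda)$, a finite-index subgroup of $G$.

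*Step 2: negligible elements.* Call an element of $G$ *negligible* if some positive power of it lies in $\ker\theta$. Products of commuting negligible elements are negligible, and so are all elements of the groups $G_A$. Since $\Lambda$ is torsion-free, $\theta$ kills every negligible element of $G'$.

Cap the boundary circles with discs marked by points $p$ and $q$. We claim that the Dehn twist $T_\delta$ is negligible for every curve $\delta\subset Q\setminus\{x\}$ that bounds a disc in the capped surface.

- If $x$ can be joined to $\partial Q$ without crossing $\delta$, then $T_\delta$ lies in some $G_A$.
- If the disc contains $x$ but neither $p$ nor $q$, then $T_\delta=1$.
- Otherwise the disc contains $p$ and $q$ but not $x$. Slide $\delta$ across $x$ to obtain a disjoint curve $\delta'$ enclosing all three points. Then $T_{\delta'}$ is negligible by the first case. It commutes with $T_\delta T_{\delta'}^{-1}$, which pushes $x$ around $\delta$ and is negligible by hypothesis.

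The kernel of the capping map $G\to\operatorname{Mod}(\Sigma_{h,3})$ is generated by the two boundary twists, which are central and negligible. Hence $\theta|_{G'}$ descends to the image $\overline G{}'\subset\operatorname{Mod}(\Sigma_{h,3})$. The descended representation kills every element of $\overline G{}'$ that is the image of a negligible element.

*Step 3: a projective threefold.* Take $X$ as in Lemma 4.1; a very general curve of genus $h$ will do. Let $U\subset X^3$ be the complement of the diagonals. Through the natural map $\pi_1U\to\operatorname{Mod}(\Sigma_{h,3})$, the subgroup $\overline G{}'$ defines a connected finite étale cover $U'\to U$ and a homomorphism $\theta:\pi_1U'\to\Lambda$. This homomorphism is already surjective on one component $B$ of a fibre of the projection from $U'$ to the coordinates $(p,q)$.

Blow up $X^3$ along the small diagonal. The complement of $U$ becomes a simple normal crossings divisor. Its local fundamental groups map to groups generated by twists about disjoint curves of the kind treated in Step 2.

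Let $Z$ be a projective resolution of the normalization of this blow-up in $U'$. The normalization is already smooth over $\{p\ne q\}$, and we leave it unchanged there. By Step 2, $\theta$ has trivial local monodromy at every point of $Z\setminus U'$. It therefore extends to $\pi_1Z$.

Let $E_1,\dots,E_m\subset Z$ be the closures of the components of the preimage of $(\Delta_{xp}\cup\Delta_{xq})\setminus\Delta_{pq}$. A loop in one of these components can be pushed into $U'$ while keeping the two colliding points close together. Its mapping class then preserves a small curve around those two points. It thus lies in the image of some $G_A$, and is killed by $\theta$. Such loops generate the fundamental group of the normalization of $E_j$, so $\theta$ is trivial on that group.

*Step 4: the divisor.* Apply (Sh) to $\tau\circ\theta$. The resulting morphism contracts each $E_j$ to a point and does not contract the closure of $B$. Pull back a hyperplane section avoiding the finitely many images of the $E_j$. We obtain an effective nef divisor on $Z$ that is disjoint from the $E_j$ and has positive degree on the closure of $B$.

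Its pushforward $H$ to $X^3$ satisfies the hypothesis of Lemma 4.1. By the projection formula, $H$ has positive degree on $X\times\{(p,q)\}$. This is a contradiction. ∎

**Proposition 4.3.** *Let $R$ be a possibly punctured surface with one boundary circle, and let $*\in\partial R$. Let $\sigma:\pi_1(R,*)\to\mathrm{GL}_r(\mathbb C)$ be a homomorphism fixed by a finite-index subgroup of $\operatorname{Mod}(R)$. Let $T\subset R$ be a compact subsurface with one boundary circle and odd genus $t$, where $3\le t\le\operatorname{genus}(R)-3$. Then $\sigma(\pi_1T)$ is finite.*

*Proof.* First, $\sigma$ has finite order on every nonseparating simple curve. Such a curve is represented by a based loop $\alpha$ belonging to a handle $(\alpha,\beta)$ for which the Dehn twist acts by $\alpha\mapsto\alpha$, $\beta\mapsto\beta\alpha$. If the $j$-th power of the twist fixes $\sigma$, then $\sigma(\alpha)^j=1$.

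Write $t=2h-1$, and let $Q$ be as in Proposition 4.2. Let $\widetilde Q\to Q$ be a connected double cover that is trivial over both boundary circles. Then $\widetilde Q$ has genus $t$ and four boundary circles. Attaching a five-holed sphere along these four circles gives a surface of genus $t+3$ with one boundary circle. By change of coordinates, after pushing $T$ into the interior, we may therefore embed $\widetilde Q$ in the interior of $R$ so that it contains $T$ and has connected complement.

Frame the local system of $\sigma$ on $\widetilde Q$ by transporting a basis from $*$ through the complement. A mapping class of $\widetilde Q$ whose extension by the identity fixes $\sigma$ also fixes this framed local system. So the framed local system has finite $\operatorname{Mod}(\widetilde Q)$-orbit. A finite-index subgroup of $\operatorname{Mod}(Q)$ lifts to $\operatorname{Mod}(\widetilde Q)$. Hence the framed pushforward $\mathbb L$ on $Q$ also has finite orbit.

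Let $\delta\subset Q$ bound a pair of pants together with $\partial Q$. Its preimage consists of two curves. Each is nonseparating in $R$, because each of its two sides in $\widetilde Q$ meets $\partial\widetilde Q$. Hence $\mathbb L$ has finite order monodromy around $\delta$.

By Proposition 4.2, $\mathbb L$ has finite monodromy. So $\sigma(\pi_1\widetilde Q)$ is finite, and therefore so is $\sigma(\pi_1T)$. ∎

## 5. Proof of Theorem B

Put $l=\lfloor4\log_2r\rfloor+7$ and $b=6l$. Then $2^l>64r^4$, so Proposition 2.1 applies to representations of dimension $r^2$. The hypothesis gives $g>48\log_2r+87\ge2b+3$, so
$$g-b\ge b+4.$$
Fix an embedding $K\subset\mathbb C$.

**Claim.** *If $\operatorname{End}\rho$ satisfies $(\star)$, then $\rho(\pi_1R_b)$ is virtually unipotent.*

Let $\sigma$ be the associated graded of the socle filtration of $\rho|_{\pi_1R_b}$ over $K$. Its formation commutes with extension of scalars, and it preserves an $\mathcal O_K$-lattice. By Proposition 3.1, $\sigma$ is fixed by a finite-index subgroup of $\operatorname{Mod}(R_b)$. We must show that $\sigma$ has finite image.

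Let $\iota:K\to\mathbb C$ be any embedding. Let $W$ be the $r^2$-dimensional space of sesquilinear forms on $\sigma\otimes_\iota\mathbb C$. It is an MCG-finite representation for the interior of $R_b$, which is a punctured surface of genus at least $b+4$. Apply Proposition 2.1 to this surface. After moving the standard loops by a mapping class, we obtain a decomposition $S'\cup R'$, with $S'$ of genus $b$, for which $W$ satisfies $(\star)$.

Let $x$ be a nonseparating simple based loop in $R'$. Then $S'\cup x$ lies in a compact subsurface with one boundary circle and odd genus $b+1$. By Proposition 4.3, the group
$$G_x=\sigma(\langle\pi_1S',x\rangle)$$
is finite. In particular, there is a positive definite Hermitian form $v\in W$ fixed by $\pi_1S'$. Choose it once, independently of $x$.

Give $W$ a $G_x$-invariant inner product, and apply $(\star)$ with $\lambda=\langle\,\cdot\,,v\rangle$. We get $\langle xv,v\rangle=\langle v,v\rangle$. Since $x$ acts unitarily, $xv=v$.

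Such loops $x$ generate $\pi_1R'$, by (F2). Hence $\sigma\otimes_\iota\mathbb C$ is unitary. This holds for every $\iota$, so the image of $\sigma$ is bounded and discrete in $\prod_\iota\mathrm{GL}_r(\mathbb C)$. It is therefore finite, which proves the Claim.

Since $g-b>b$, some $f_0\in\operatorname{Mod}(\Sigma,*)$ carries $\pi_1S_b$ into a conjugate of $\pi_1R_b$. Let $\rho\circ f$ represent a uniformly random class in the orbit of $\rho$. By Proposition 2.1, each of $\operatorname{End}(\rho\circ f)$ and $\operatorname{End}(\rho\circ f\circ f_0)$ satisfies $(\star)$ with probability greater than $1/2$. So for some $f$ both do.

By the Claim, $\rho\circ f$ is then virtually unipotent on both $\pi_1R_b$ and $\pi_1S_b$. Take $S=f(S_b)$ and $R=f(R_b)$. ∎

## 6. Proof of Theorem A

Suppose $r<2^{(g-87)/48}$. We show that $\mathbb V$ has finite monodromy. Let $\mathbb U$ be $\mathbb V$ regarded as a $\mathbb Z$-local system. Then $\mathbb U_{\mathbb C}=\bigoplus_\iota\mathbb V\otimes_\iota\mathbb C$ underlies an integral PVHS.

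**Step 1: the orbit is finite.** For each rank $m$, consider the analytic set in (EK)(a). Its components of dimension $\dim M$ are connected components of the covering space and are finite over $M$. They therefore consist of local systems with finite orbit. The other components have nowhere dense closed analytic images in $M$.

A very general curve avoids these images for all $m$, so $\mathbb U_{\mathbb C}$ is MCG-finite. It is semisimple, as it underlies a PVHS, and so it has only finitely many direct summands up to isomorphism. Hence the monodromy representation of $\mathbb V$ is MCG-finite as well.

Theorem B now gives a decomposition $\Sigma=S\cup R$ such that $\mathbb V$, and hence $\mathbb U$, has virtually unipotent monodromy on each piece.

**Step 2: degeneration.** By (EK)(b), the variation extends to an integral PVHS on the universal punctured curve over a finite cover of $\mathcal M_{g,n}$.

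Let $\mathcal C\to\mathbb D$ be a plumbing family of pointed curves over a disc that pinches $\partial S$. Its central fibre is a union $C_S\cup C_R$ of two smooth curves meeting at one node. Let $\mathcal C^\circ$ be the complement of the central fibre and the marked sections.

After a base change $t\mapsto t^e$, the punctured disc lifts to the above finite cover, compatibly with the marking by $\Sigma$. We obtain an integral PVHS on $\mathcal C^\circ$ whose monodromy on a fibre is that of $\mathbb U_{\mathbb C}$.

The component $C_S$ has a neighbourhood whose intersection with $\mathcal C^\circ$ has fundamental group $\pi_1S\times\mathbb Z$. The second factor is generated by a loop around $C_S$, which acts quasi-unipotently by (H). So the monodromy group of this neighbourhood is virtually unipotent. The same holds for $C_R$.

Pass to the finite cover of $\mathcal C^\circ$ on which the integral monodromy is trivial modulo $3$. A quasi-unipotent integral matrix congruent to $1$ modulo $3$ is unipotent. So on the preimages of the two neighbourhoods, the monodromy groups are unipotent. This includes the local monodromy around the marked sections.

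Normalize $\mathcal C$ in this cover and resolve singularities. This gives a smooth surface $\mathcal Y$, proper over $\mathbb D$, with normal crossings boundary. Let $\mathcal E$ be the canonical extension of the flat bundle to $\mathcal Y$, with Hodge subbundles $F^p$.

**Step 3: degrees.** Write the central fibre of $\mathcal Y$ as $\sum_jm_jD_j$. Each $D_j$ maps into $C_S$ or into $C_R$. By Kolchin's theorem, the local system near $D_j$ is thus an iterated extension of constant local systems.

The canonical extension is an exact functor on local systems with unipotent local monodromy. So $\mathcal E|_{D_j}$ is an iterated extension of trivial bundles, and every subbundle of it has degree at most zero. For a smooth fibre $\mathcal Y_t$ we conclude that
$$\deg F^p|_{\mathcal Y_t}=\sum_jm_j\deg F^p|_{D_j}\le0\qquad\text{for all }p.$$

By (H), applied on each component of $\mathcal Y_t$, every $F^p|_{\mathcal Y_t}$ is flat. The Hodge decomposition and the positive definite Hodge metric are then flat too. So a finite-index subgroup of the monodromy group of $\mathbb U$ is both unitary and integral, and hence finite.

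Thus $\mathbb V$ has finite monodromy, contrary to the hypothesis. ∎
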